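\documentclass[11pt,leqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{convention}[thm]{Convention}
\newtheorem{rec}[thm]{Recollection}

\newcommand{\bS}{\mathbb S}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\bE}{\mathbb E}
\newcommand{\EE}{\mathbf E}
\newcommand{\CC}{\mathbf C}
\newcommand{\FF}{\mathbf F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\HW}{H\underline W}
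\newcommand{\K}{\mathrm K}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Aut}{\mathrm{Aut}}

\title[Lichtenbaum--Quillen for higher real K-theories]{The Lichtenbaum--Quillen property\\ for higher real K-theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Lichtenbaum--Quillen conjecture of Ausoni and Rognes for the higher real K-theories $E_n^{hG}$ at the prime $2$, for every height $n$ and every finite cyclic subgroup $G$ of the Morava stabilizer group. Unless $n\equiv 2 \pmod 4$, these are all the finite subgroups. For cyclic $2$-groups we deduce that $\K(E_n^{hG})\to \K(E_n)^{hG}$ is an equivalence in large degrees modulo any type $n+1$ complex. To do this, we determine the equivariant slices of Lubin--Tate theory and show that modules over the slice tower form a regular model of $E_n^{hG}$, to which both d\'evissage and trace methods apply. We also give a criterion for boundedness of topological cyclic homology that requires no complex orientation.
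\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Waldhausen~\cite{Wal84} recast the Lichtenbaum--Quillen conjecture as the assertion that the algebraic K-theory of a suitable ring agrees in large degrees with its height one localization. Ausoni and Rognes~\cite{AR02,AR08} proposed an analogue at every height. For a suitably finite $K(n)$-local $\bE_\infty$-ring $A$, such as a Galois extension of the $K(n)$-local sphere, and a type $n+1$ complex $F$, they conjectured that
\[ F\otimes \K(A)\longrightarrow v_{n+1}^{-1}F\otimes \K(A) \]
is an equivalence in large degrees.

The connective version of this problem has been solved for truncated Brown--Peterson spectra. Hahn and Wilson~\cite{HW22} treated the $\bE_3$ $\MU$-algebra forms of $\BP\langle n\rangle$, and Angelini-Knoll~\cite{AK26} extended their theorem to all $\bE_1$ $\MU$-algebra forms by computing syntomic cohomology. These rings are connective and complex oriented, and their homotopy rings are regular.

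The higher real K-theories $E_n^{hG}$, which generalize $\mathrm{KO}$, have none of these properties when $G$ has even order. Trace methods do not apply to them directly, and the expected localization sequences relating connective and periodic theories fail above height one~\cite{ABG18}. Moreover, $G$ fixes the closed point of Lubin--Tate space, so the twisted group ring $\pi_0E_n[G]$ has infinite global dimension. We get around this by using a category of genuine equivariant modules in place of a connective cover.

Let $\Gamma$ be a formal group of height $n\ge 1$ over $k=\overline{\bF}_2$, and let $E=E_n$ be its Lubin--Tate spectrum. We write $W=W(k)$, and $L_n^f$ for localization at $\mathbb Q\oplus T(1)\oplus\cdots\oplus T(n)$.

\begin{thmx}[Theorem~\ref{thm:main} and Corollaries~\ref{cor:LQ}, \ref{cor:descent}]\label{A}
Let $G\subset\Aut(\Gamma)$ be a finite cyclic subgroup.
\begin{enumerate}
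\item \textup{(Boundedness)} For every finite $2$-local spectrum $V$ of type at least $n+2$, the spectrum $V\otimes\K(E_n^{hG})$ is bounded above.
\item \textup{(Lichtenbaum--Quillen)} The fiber of $\K(E_n^{hG})_{(2)}\to L_{n+1}^f\K(E_n^{hG})$ is bounded above.
\item \textup{(Descent)} If $G$ is a $2$-group and $F$ is a finite $2$-local spectrum of type $n+1$, then the fiber of $F\otimes \K(E_n^{hG})\to F\otimes\K(E_n)^{hG}$ is bounded above.
\end{enumerate}
\end{thmx}

\begin{remark}
For $\mathrm{KO}$, the Lichtenbaum--Quillen property follows from the computation of Angelini-Knoll, Ausoni and Rognes~\cite{AKAR}, together with d\'evissage~\cite{BM08,BL14}. Other periodic examples include $\mathrm{KU}$, Morava K-theory~\cite{AKHW24}, and the $K(1)$-local sphere at primes $p\ge5$~\cite{Lev22,BHLS23}. The $T(n+1)$-local form of (3) is a theorem of Clausen, Mathew, Naumann and Noel~\cite{CMNN24}. What (3) adds is descent before inverting $v_{n+1}$.
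\end{remark}

\begin{remark}
By Hewett~\cite{Hew95}, a finite subgroup of $\Aut(\Gamma)$ is cyclic unless it contains $Q_8$, which requires $n\equiv2\pmod 4$. So Theorem~\ref{A} covers all finite subgroups at all other heights. We do not prove the conjecture for groups containing $Q_8$, for higher real K-theories at odd primes, or for the $K(n)$-local sphere. Our proof relies on the slice theorem of Hill, Hopkins and Ravenel~\cite{HHR16}, which concerns cyclic $2$-groups.
\end{remark}

The proof starts from the following computation. Let $G$ be cyclic of order $w=2^r\ge2$, so that $n=mw/2$ for an integer $m$. Regard $E$ as a cofree $G$-spectrum and let $\EE$ be its regular slice tower.

\begin{thmx}[Theorem~\ref{thm:slices}]\label{B}
The graded $\bE_\infty$-ring $\gr\,\EE$ is a completion of the twisted Laurent polynomial ring
\[ \HW\otimes \bS[G\cdot\bar t_1,\dots,G\cdot\bar t_{m-1},G\cdot\bar u][N_{C_2}^G(\bar u)^{-1}]. \]
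\end{thmx}

\begin{remark}
On underlying homotopy groups this is due to Beaudry, Hill, Shi and Zeng~\cite{BHSZ21}, whose result we use. For $G=C_2$ it follows from work of Hahn and Shi~\cite{HS20}.
\end{remark}

Let $\cM$ be the category of compact filtered $\EE$-modules, and $\cM_0$ that of compact graded $\gr\,\EE$-modules. We think of $\cM$ as a family with special fiber $\cM_0$ and generic fiber $\Perf(E^{hG})$. The special fiber is regular because cohomological Mackey functors for $G$ over $W$ have finite global dimension.

\begin{thmx}[Propositions~\ref{prop:relative}, \ref{prop:regular} and \ref{prop:devissage}]\label{C}
There are fiber sequences, the second after $2$-completion,
\[ \K(\cT)\to\K(\cM)\to\K(E^{hG})\qquad\text{and}\qquad \TC(X_1)\to\K(\cM)\to\K(\cM_0), \]
where $X_\bullet$ is the filtered topological Hochschild homology of $\cM$. The categories $\cT$ and $\cM_0$ have bounded $t$-structures, and their K-theories are bounded above modulo any finite complex of type at least $2$.
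\end{thmx}

It remains to bound $\TC(X_1)$. In~\cite{HW22,AK26} the corresponding step uses the $\MU$-algebra structure to locate $v_{n+1}$ in negative cyclic homology. We use Adams vanishing lines instead. The resulting criterion holds at every prime.

\begin{thmx}[Section~\ref{sec:TC}]\label{D}
Let $p$ be a prime and $X$ a filtered cyclotomic spectrum with the following properties.
\begin{enumerate}
\item[(a)] The spectra $X_a$, $a\ge1$, are bounded below, and their connectivity tends to infinity.
\item[(b)] The graded cyclotomic spectrum $\gr X$ is a $\THH(\bZ)$-module. There are integers $\lambda\ge0$ and $c$ such that, for all $a\ge1$, the fiber of $\varphi\colon \gr^aX/p\to(\gr^{pa}X)^{tC_p}/p$ is $(\lambda a+c)$-truncated, and $(\gr^aX)^{tC_p}/p=0$ if $p\nmid a$.
\item[(c)] $X$ is a module over a filtered cyclotomic $\bE_\infty$-ring $O$ such that $F\otimes\operatorname{colim}O=0$ for some nonzero finite $p$-local spectrum $F$.
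\end{enumerate}
Then $V\otimes\TC(X_1)$ is bounded above for some nonzero finite $p$-torsion spectrum $V$.
\end{thmx}

A spectrum is \emph{$d$-truncated} if its homotopy vanishes above degree $d$. Filtered objects are indexed by $\bZ$, with structure maps $\tau\colon X_{j+1}\to X_j$ and shifts $X(a)_j=X_{j-a}$. The symbol $\K$ denotes nonconnective K-theory.

\section{The slice filtration}\label{sec:slices}
We introduce pure slices in Section~\ref{sec:pure} and prove that the slices of $E$ are pure in Section~\ref{sec:purity}. We identify the ring that they form in Section~\ref{sec:graded}.

\begin{convention}
Until Section~\ref{sec:LQ}, the group $G=\langle\gamma\rangle$ has order $w=2^r\ge 2$, and $G$-spectra are genuine and $2$-local. We write $\rho_H$ for the real regular representation of $H\subset G$, and $\rho=\rho_G$.
\end{convention}

\subsection{Pure slices}\label{sec:pure}
We use the regular slice filtration~\cite{Ull13}, in the form given by Hill and Yarnall~\cite{HY18}.

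\begin{defin}
Write $X\ge j$ if $\Phi^HX$ is $\lceil j/|H|\rceil$-connective for all $H\subset G$. Write $X<j$ if the space of maps $Y\to X$ is contractible whenever $Y\geq j$. A \emph{$j$-slice} is a $G$-spectrum that is $\ge j$ and $<j+1$. A \emph{cell of dimension $j$} is a $G$-spectrum $G_+\wedge_HS^{l\rho_H}$ with $l|H|=j$.
\end{defin}

Let $P_jX\to X$ be the universal map from a $G$-spectrum that is $\ge j$. Tensor products add the lower bounds, so the slice tower $X\mapsto P_\bullet X$ is lax symmetric monoidal.

\begin{lem}\label{lem:cells}
Suppose $X\ge j$.
\begin{enumerate}
\item We have $\Sigma X\ge j+1$, $\Sigma^{-1}X\ge j-w$ and $\Sigma^{\pm\rho}X\ge j\pm w$.
\item We have $X\ge j+1$ if and only if $[S,X]=0$ for all cells $S$ of dimension $j$.
\item If $Y\ge j$ and $Y\to X$ is surjective on $[S,-]$ for all cells $S$ of dimension $j$, then its cofiber is $\ge j+1$.
\end{enumerate}
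\end{lem}
\begin{proof}
Part (1) is immediate. If $|H|$ does not divide $j$, then $\lceil j/|H|\rceil=\lceil (j+1)/|H|\rceil$. If $j=l|H|$, then the $H$-spectrum $\Sigma^{-l\rho_H}X$ is connective. It is $1$-connective exactly when its $\underline\pi_0$ vanishes, and also exactly when all its geometric fixed points are $1$-connective. This gives (2). Part (3) follows from (2), since $[S,\Sigma Y]=0$.
\end{proof}

By iterating (3), every $X\ge j$ is built from cells of dimension $\ge j$. Hence slices commute with filtered colimits. A $j$-slice is bounded below and $\max(j,0)$-truncated. If $X\ge j$ and $Y$ is a $j$-slice, the space of maps $X\to Y$ is discrete by (1).

\begin{defin}
A $j$-slice $Y$ is \emph{pure} if $\Phi^HY=0$ whenever $|H|\nmid j$, and if, whenever $j=l|H|$, the $H$-spectrum $\Sigma^{-l\rho_H}Y$ is the Eilenberg--MacLane spectrum of the fixed point Mackey functor of a $\bZ[H]$-module. A $G$-spectrum is \emph{pure} if all its slices are.
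\end{defin}

The tensor product of $H\underline{\bZ}_{(2)}$ or $\HW$ with a sum of cells of dimension $j$ is a pure $j$-slice. Pure $j$-slices are closed under sums, retracts and filtered colimits. By Lazard's theorem they are therefore closed under flat base change over a discrete commutative ring.

\begin{lem}\label{lem:pure}
Let $Y$ be a pure $j$-slice.
\begin{enumerate}
\item An underlying equivalence from a pure $j$-slice to $Y$ is an equivalence.
\item If $X\ge j$, a map $X\to Y$ that is zero on underlying homotopy groups is null.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), the map is an $H$-equivalence when $|H|$ divides $j$, and the remaining geometric fixed points vanish. For (2), Lemma~\ref{lem:cells}(3) reduces us to a cell $X=G_+\wedge_HS^{l\rho_H}$ of dimension $j$. Then $[X,Y]$ is a group of $H$-invariants in the underlying homotopy of $\Sigma^{-l\rho_H}Y$.
\end{proof}

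\begin{remark}\label{rem:fg}
Suppose a connective $\bE_\infty$-ring with noetherian $\pi_0$ acts on a bounded below $G$-spectrum $Y$. By isotropy separation, all the modules $\pi_i^HY$ are finitely generated if and only if all the $\pi_i\Phi^HY$ are. In particular, this holds for a pure slice whose underlying homotopy group is finitely generated.
\end{remark}

\subsection{Purity of Lubin--Tate theory}\label{sec:purity}
Let $R=N_{C_2}^G\MU_{\mathbb R}$ and $q=2^m-1$. The symbol $G\cdot x$ stands for the list $x,\gamma x,\dots,\gamma^{w/2-1}x$.

\begin{rec}\label{rec:input}
We use the following results.
\begin{enumerate}
\item The slices of $R$ are tensor products of $H\underline{\bZ}_{(2)}$ with sums of cells, so $R$ is pure. Its underlying homotopy is $\bZ_{(2)}[G\cdot r_1,G\cdot r_2,\dots]$ with $|r_i|=2i$~\cite[\S\S5--6]{HHR16}.
\item For both $R$ and $E$, each underlying class $x$ of degree $2i$ lifts uniquely to a class $\bar x\in\pi^{C_2}_{i\rho_{C_2}}$~\cite{HHR16,HS20}.
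\item There is a $G$-equivariant isomorphism
\[ \pi_*E\cong W[G\cdot t_1,\dots,G\cdot t_{m-1},G\cdot u^{\pm1}]^\wedge_{\fm},\qquad |t_i|=2(2^i-1),\quad |u|=2, \]
where $\gamma^{w/2}$ negates the generators and
\[ \fm=(G\cdot t_1,\dots,G\cdot t_{m-1},G\cdot(u-\gamma u))=(2,v_1,\dots,v_{n-1}). \]
There is an equivariant homotopy ring map $\phi\colon R\to E$. It factors through $N_{C_2}^G\BP_{\mathbb R}$, whose generators $t_i$ it sends to $t_i$, $u^q$ or $0$ according as $i<m$, $i=m$ or $i>m$~\cite[Theorems~1.3, 1.5, 1.7]{BHSZ21}.
\item The map $E^{hG}\to E$ is a faithful $G$-Galois extension~\cite[Appendix~B]{CMNN20}. In particular $E^{tG}=0$, so $EG_+\otimes E\simeq E$.
\end{enumerate}
The statements in (3) are proved in~\cite{BHSZ21} for a particular pair $(\Gamma,G)$ over a finite field. They hold in our setting by extension of scalars. Indeed, $\Gamma$ is unique over $k$, and by the Skolem--Noether theorem its cyclic groups of automorphisms of order $w$ are conjugate in $\Aut(k,\Gamma)$.
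\end{rec}

Choose $r_{2^i-1}=t_i$, and choose the other $r_i$ in the kernel of the Quillen idempotent. Let $J$ be the set of positive integers other than $1,3,\dots,2^m-1$, so that $\phi(r_i)=0$ for $i\in J$. Using the twisted monoid rings of~\cite[\S2.4]{HHR16}, form the $R$-module
\[ M=R\otimes_{\bS[G\cdot\bar r_i\,:\,i\in J]}\bS. \]
Its underlying homotopy is $M_*=\bZ_{(2)}[G\cdot t_1,\dots,G\cdot t_m]$.

A twisted monoid ring is a sum of cells, and we filter it by their dimension. By Lemma~\ref{lem:pure}(1), the map $H\underline{\bZ}_{(2)}\otimes\bS[G\cdot\bar r_i:i\ge1]\to\gr P_\bullet R$ is an equivalence. So the filtration $P_\bullet R\otimes_{\bS[G\cdot\bar r_i:i\in J]}\bS$ of $M$ has $j$-th term $\ge j$, and its $j$-th layer is a pure $j$-slice. It is therefore the slice tower, and $M$ is pure.

We need to map $M$ to $E$, although $\phi$ is only a homotopy ring map.

\begin{lem}\label{lem:map}
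The $E$-module structure on the $G$-spectrum $E$ extends to an $E\otimes R$-module structure for which there is an $R$-module map $M\to E$ inducing $\phi\colon M_*\to\pi_*E$.
\end{lem}
\begin{proof}
Since $E$ is cofree, we may work with Borel $G$-spectra. Put $Q=E\otimes R$. The map $\phi$ gives an equivariant ring homomorphism $\theta\colon\pi_*Q\to\pi_*E$, which factors through the quotient ring $E_*M=E_*\MU\otimes_{\MU_*}M_*$. For every $s\in\pi_0Q$ such that $\theta(s)$ is a unit, invert the norm of $s$, an element of $\pi_0Q^{hG}$, on the $Q$-module $E\otimes M$. Call the result $T$. Then $\pi_*T$ is the localization of $E_*M$ at $\theta^{-1}(\fm)$.

Let $\mathfrak n\subset M_*$ be the preimage of $\fm$. By Recollection~\ref{rec:input}(3), the map $(M_*)_{\mathfrak n}\to\pi_*E$ is faithfully flat, and $2,v_1,\dots,v_{n-1}$ is a regular sequence in $(M_*)_{\mathfrak n}$ with quotient $\bF_2[t_m^{\pm1}]$. Since $E_*M$ is flat over $M_*$, this sequence is regular on $\pi_*T$. The ideals $(2,\dots,v_i)$ are invariant, so the same holds for the sequence coming from $\pi_*E$. The quotient $\pi_*T/\fm$ is the localization, at a $k[u^{\pm1}]$-valued point, of
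\[ k[u^{\pm1}]\otimes_{\MU_*}\MU_*\MU\otimes_{\MU_*}\bF_2[t_m^{\pm1}]. \]
This ring classifies strict isomorphisms between two formal group laws of height $n$, and $v_n$ is an odd power of $t_m$. By Lazard's theorem it is ind-\'etale over $k[u^{\pm1}]$. Hence $\pi_*T/\fm=k[u^{\pm1}]$, and the unit $E\to L_{K(n)}T$ is an equivalence.

This gives the module structure and the map $M\to L_{K(n)}T\simeq E$. The homomorphism $\theta$ extends to $\pi_*L_{K(n)}T$ as the inverse of the unit, so the map induces $\phi$.
\end{proof}

\begin{prop}\label{prop:pure}
The $G$-spectrum $E$ is pure.
\end{prop}
\begin{proof}
Let $R'$ and $M'$ be obtained from $R$ and $M$ by inverting $N_{C_2}^G(\bar t_m)$. They are filtered colimits of $\rho$-desuspensions of pure $G$-spectra, so they are pure. Choose algebra generators $g_1,\dots,g_s$ of $(M'_0)^G$ that lie in $\mathfrak nM'_*$. Since $\mathfrak n$ is $G$-stable, it is the radical of $(2,g)M'_*$. By purity, $\pi_0^GR'$ is the ring of invariants in the underlying $\pi_0R'$. So the $g_i$ lie in $\pi_0^GR'$ and act on the slice tower of any $R'$-module.

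Let $\beta$ range over Teichm\"uller lifts of an $\bF_2$-basis of $k$. Multiplying the map of Lemma~\ref{lem:map} by the classes $\beta N_{C_2}^G(\bar u)^i$ gives an $R'$-module map
\[ Y=\bigoplus_{0\le i<q}\ \bigoplus_\beta\Sigma^{i\rho}M'\longrightarrow E. \]
It extends to the $(2,g)$-completion $Y^\wedge$. The substitution $t_m\mapsto u^q$ is \'etale, and the powers $u^{iw/2}$ for $0\le i<q$ are a basis of $k[u^{\pm1}]$ over $k[t_m^{\pm1}]$. Thus $Y^\wedge\to E$ is an underlying equivalence. The composite $E\simeq EG_+\otimes Y^\wedge\to Y^\wedge\to E$ exhibits $E$ as a retract of $Y^\wedge$. It remains to prove that $Y^\wedge$ is pure.

Consider the filtration $(P_jY)^\wedge$. Each slice of $M'$ is a bounded $\bZ_{(2)}[g]$-module with finitely generated homotopy groups, by Remark~\ref{rem:fg}. The $j$-th layer of our filtration is therefore
\[ \bigoplus_{0\le i<q}\Sigma^{i\rho}\,\gr^{j-iw}P_\bullet M'\otimes_{\bZ_{(2)}[g]}W[[g]], \]
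which is a pure $j$-slice. Completion preserves ordinary connectivity, so $(P_{j'}Y)^\wedge\ge j$ for $j'\gg0$. It follows that $(P_jY)^\wedge\ge j$. Completion is a limit of Koszul complexes on $s+1$ elements, so Lemma~\ref{lem:cells}(1) gives $(Y/P_{j'}Y)^\wedge<j'+(s+1)w$. Taking $j'\ll0$ shows that $(Y/P_jY)^\wedge<j$. Hence $(P_\bullet Y)^\wedge$ is the slice tower of $Y^\wedge$.
\end{proof}

\subsection{The associated graded ring}\label{sec:graded}
Put $\EE=P_\bullet E$ and
\[ \Pi=\bS[G\cdot\bar t_1,\dots,G\cdot\bar t_{m-1},G\cdot\bar u]. \]
The $\bE_1$-map $\Pi\to E$ lifts to a filtered map into $\EE$. By Proposition~\ref{prop:pure}, $\gr^0\EE$ is the fixed point Green functor of $\pi_0E$. We obtain a graded $\bE_1$-map $\HW\otimes\Pi\to\gr\,\EE$.

The source is homotopy commutative by Lemma~\ref{lem:pure}(2). All the mapping spaces involved are discrete, so the source is an $\bE_\infty$-ring and the map is an $\bE_\infty$-map. Define
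\[ \CC=(\HW\otimes\Pi)[N_{C_2}^G(\bar u)^{-1}]. \]
Choose generators $f_1,\dots,f_s\in\fm$ for the $W$-algebra $\pi_0^G\CC^0$. Let $Z_0=W[f_1,\dots,f_s]$ be the polynomial ring on these symbols, and let $Z=W[[f_1,\dots,f_s]]$.

\begin{thm}\label{thm:slices}
The map $\CC\otimes_{Z_0}Z\to\gr\,\EE$ is an equivalence of graded $\bE_\infty$-rings in $G$-spectra.
\end{thm}
\begin{proof}
Both sides consist of pure slices, because $Z$ is flat over $Z_0$. The underlying homotopy of each $\CC^j$ is finite over $Z_0$, so tensoring with $Z$ completes it at $(2,f)$. This ideal has radical $\fm$, since $\fm$ is $G$-stable. Now apply Recollection~\ref{rec:input}(3) and Lemma~\ref{lem:pure}(1).
\end{proof}

The regularity of $\CC$ comes from the next two facts.

\begin{rec}\label{rec:Mackey}
Let $U=\bigoplus_{H\subset G}G/H_+$. The functor $\map(U,-)$ identifies $\HW$-modules with the derived category of the finite $W$-algebra $\Xi=\mathrm{End}_{W[G]}(\bigoplus_HW[G/H])$. This algebra has finite global dimension~\cite[Theorem~E]{TW13}.
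\end{rec}

\begin{lem}\label{lem:diagonal}
As a graded $\CC$-bimodule over $\HW$, the ring $\CC$ has a finite filtration with layers $\CC\otimes_{\HW}(Y\otimes\CC)$, where each $Y$ is a finite $G$-spectrum placed in a single weight.
\end{lem}
\begin{proof}
A free algebra on a class $\bar x$ of degree $i\rho_{C_2}$ has the bimodule resolution
\[ \bS[\bar x]\otimes S^{i\rho_{C_2}}\otimes\bS[\bar x]\to\bS[\bar x]\otimes\bS[\bar x]\to\bS[\bar x]. \]
The norm of this two-step filtration is a finite filtration of $\bS[G\cdot\bar x]$. By the distributive law~\cite[Appendix~A.3]{HHR16}, its layers are free bimodules on finite $G$-spectra. Take the tensor product over the generators of $\Pi$, tensor with $\HW$, and invert $N_{C_2}^G(\bar u)$ on both sides.
\end{proof}

\begin{remark}\label{rem:trivial}
Restricting from $C_2$ gives Theorem~\ref{thm:slices} and Lemma~\ref{lem:diagonal} for the trivial group, with $\Xi=W$. All the arguments below apply to the trivial group if one reads $w=2$ and $\Sigma^\rho=\Sigma^2$.
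\end{remark}

\section{Hochschild homology}\label{sec:THH}
We define the category $\cM$ and bound the connectivity of its Hochschild homology in Section~\ref{sec:model}. We study the Frobenius in Section~\ref{sec:Frob}.

\subsection{Modules over the slice tower}\label{sec:model}
\begin{defin}
Let $\fM$ be the category of $\EE$-modules in filtered $G$-spectra, and $\fM_0$ the category of $\gr\,\EE$-modules in graded $G$-spectra. Let $\cM$ and $\cM_0$ be their subcategories of compact objects. Let $\cT\subset\cM$ be the thick subcategory generated by the cofibers of $\tau$.
\end{defin}

The unit $N_{C_2}^G(\bar u)$ gives a periodicity equivalence
\begin{equation}\label{eq:period}
\Sigma^\rho Y_j\simeq Y_{j+w}
\end{equation}
for all $Y$ in $\fM$ or $\fM_0$. Inverting $\tau$ in $\fM$ gives the category of $E$-modules in $G$-spectra. By Recollection~\ref{rec:input}(4), this is the category of $E^{hG}$-modules. We get a localization sequence
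\begin{equation}\label{eq:loc}
\K(\cT)\to\K(\cM)\to\K(E^{hG}).
\end{equation}

Call a small idempotent complete stable category $\cN$ \emph{filtered} if it is a module over compact filtered spectra. It is then enriched in filtered spectra by $\map_a(x,y)=\map(x(a),y)$. The cyclic bar construction of this enrichment is a filtered cyclotomic spectrum $\THH^{\mathrm{fil}}(\cN)$, with Frobenius maps from level $a$ to the $C_p$-Tate construction of level $pa$; see~\cite[Appendix~A]{AMMN22} for the construction. It is Morita invariant and takes localization sequences of filtered categories to cofiber sequences~\cite{HSS17}. We set
\[ X=\THH^{\mathrm{fil}}(\cM). \]

We do not have a connective generator for $\cM$, but there is one on each isotropy stratum.

\begin{lem}\label{lem:strata}
The category $\cM$ has a finite filtration by filtered subcategories whose idempotent completed quotients $\cM^H$ are indexed by the subgroups $H\subset G$. Writing $h=|H|$, they have the following properties.
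\begin{enumerate}
\item The spectrum $\THH^{\mathrm{fil}}(\cM^H)_a$ is $\lceil a/h\rceil$-connective.
\item As a thick subcategory, $\cM^H$ is generated by one object, whose filtered endomorphism ring $B$ has $\lfloor a/h\rfloor$-connective $a$-th term.
\end{enumerate}
In particular, $X_a$ is $\lceil a/w\rceil$-connective for $a\ge0$.
\end{lem}
\begin{proof}
The subgroups of $G$ form a chain. Filter $\cM$ by the subcategories generated by the $\EE(a)\otimes G/K_+$ with $K\subset H$ and $a\in\bZ$. The functor $\Phi^H$ identifies the quotient $\cM^H$ with the compact filtered modules over the twisted group ring $\FF=(\Phi^H\EE)[G/H]$.

Each $\FF_j$ is $\lceil j/h\rceil$-connective. This property of filtered spectra is preserved by tensor products and colimits, which proves (1).

By~\eqref{eq:period}, the object $\bigoplus_{0\le i<w}\Sigma^{\lceil i/h\rceil}\FF(i)$ is a generator. The spectrum $B_a$ is the sum of the spectra $\Sigma^{\lceil l/h\rceil-\lceil i/h\rceil}\FF_{i+a-l}$ for $0\le i,l<w$. Each has connectivity at least $\lceil(i+a)/h\rceil-\lceil i/h\rceil\ge\lfloor a/h\rfloor$.
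\end{proof}

\subsection{The Frobenius}\label{sec:Frob}
As in~\cite[\S4]{HW22} and~\cite[\S3]{AK26}, we analyze the Frobenius on the associated graded.

\begin{rec}\label{rec:coeff}
For an $\bE_1$-ring $C$ and a bimodule $N$, the Tate diagonal gives a natural map
\[ \varphi_N\colon\THH(C;N)\to\THH(C;N\otimes_CN)^{tC_2} \]
between exact functors of $N$~\cite[\S6]{KMN23}. For $N=C$ it is the cyclotomic Frobenius. It is cyclically invariant: for a $(C,D)$-bimodule $N_1$ and a $(D,C)$-bimodule $N_2$, the maps for $(C,N_1\otimes_DN_2)$ and $(D,N_2\otimes_CN_1)$ agree, since both are computed from the same bisimplicial bar construction. In the graded setting, $\varphi_N$ doubles weights.
\end{rec}

\begin{thm}\label{thm:Segal}
There is an integer $c$ such that, for all $a\ge1$, the fiber of
\[ \varphi\colon\gr^aX/2\to(\gr^{2a}X)^{tC_2}/2 \]
is $(a+c)$-truncated. For odd $a$ we have $(\gr^aX)^{tC_2}/2=0$.
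\end{thm}
\begin{proof}
Let $C$ be the graded endomorphism ring of the $\CC$-module $\CC\otimes U$, and put $\widehat C=C\otimes_{Z_0}Z$. By Theorem~\ref{thm:slices} we have $\gr X=\THH(\widehat C)$. We first prove the analogous statement for the $C$-bimodule $\widehat C/2$.

By Lemma~\ref{lem:diagonal}, the bimodule $C$ is a finite extension of weight shifts of bimodules $C\otimes_\Xi L\otimes_\Xi C$. Here $L$ is a $W$-linear $\Xi$-bimodule whose total homotopy is finitely generated over $W$. So $L/2$ is a finite extension of suspensions of simple bimodules. Each of these is a tensor product over $k$ of a simple left and a simple right $\Xi$-module, and both factors are perfect by Recollection~\ref{rec:Mackey}. It follows that $\widehat C/2$ is a finite extension of bimodules
\[ N_1\otimes_k(N_2\otimes_C\widehat C), \]
where $N_1$ and $N_2$ are perfect graded $C$-modules.

By cyclic invariance, we may replace such a bimodule by the graded $W$-linear $k$-bimodule $N=N_2\otimes_C\widehat C\otimes_CN_1$. The spectrum $\widehat C^j$ is bounded below and $\max(j,0)$-truncated. Hence $N^j$ is bounded below and $(\max(j,0)+c)$-truncated, for a constant $c$.

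In $\THH(k;N\otimes_kN)$, the terms involving $N^i\otimes_kN^j$ with $i\ne j$ form an induced $C_2$-spectrum. So the Tate construction vanishes in odd weights, and in weight $2a$ we are left with $\varphi_{N^a}$. By exactness and the Postnikov filtration of $N^a$, it suffices to show that $\varphi_{N'}$ has $0$-truncated fiber for a vector space $N'=\bigoplus_Ik$. Discarding induced terms again, this is the map
\[ \textstyle\bigoplus_I\THH(k)\to\bigl(\bigoplus_I\THH(k)\bigr)^{tC_2}. \]
The Tate spectral sequence for $\THH(k)$ has a horizontal vanishing line at a finite page, so the Tate construction commutes with this sum. On each summand the map inverts the B\"okstedt generator~\cite[\S IV.4]{NS18}. This proves the statement for $(C,\widehat C/2)$. The same reduction shows that $\THH(C)/2$ is bounded below in each weight.

It remains to compare $(C,\widehat C)$ with $(\widehat C,\widehat C)$. The comparison maps on the source of $\varphi$, and on its target before the Tate construction, are obtained by applying $\THH(C)/2\otimes_{\THH(Z_0)}-$ to
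\[ \THH(Z_0;Z)\to\THH(Z)\qquad\text{and}\qquad\THH(Z_0;Z\otimes_{Z_0}Z)\to\THH(Z). \]
These spectra are connective, and the Tate construction commutes with towers whose fibers become increasingly connective. So we may replace each weight of $\THH(C)/2$ by its Postnikov layers, and then by a discrete $Z_0/2$-module $N''$ with trivial action.

The elements $f_i$ form a $2$-basis of $Z/2$, so the relative Frobenius of $Z_0/2\to Z/2$ is an isomorphism. Thus the relative cotangent complex vanishes, and $N''\otimes_{\THH(Z_0)}\THH(Z)=N''\otimes_{Z_0}Z$. The first comparison map becomes the identity. The second becomes the multiplication
\[ N''\otimes_{Z_0}Z\otimes_{Z_0}Z\to N''\otimes_{Z_0}Z. \]
Since $Z$ is flat, the Tate cohomology of the source is the tensor product of $\hat H^*(C_2;N'')$ with the Frobenius pullback of $Z/2$. The map on Tate cohomology is induced by the relative Frobenius, so it is an isomorphism.
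\end{proof}

\section{Topological cyclic homology}\label{sec:TC}
In this section $p$ is any prime, and we prove Theorem~\ref{D}. Following the strategy of Hahn and Wilson~\cite{HW22}, we show that in large degrees $\varphi$ is an isomorphism and $\can$ is zero. For the second point, we compare the given filtration with the Postnikov filtration in both directions.

Fix $X$, $O$, $\lambda$ and $F$ as in Theorem~\ref{D}. We regard $X_1$ as a cyclotomic spectrum through $X_1\to X_p^{tC_p}\to X_1^{tC_p}$.

\subsection{The choice of a finite complex}
We take $V=V_0\otimes V_1\otimes V_2$, with the following three factors.

First, let $V_0$ be the endomorphism ring of $F/p$. By (c), both $V_0\otimes O$ and $\bF_p\otimes O$ have colimit zero. So a power of $\tau$ vanishes in each of these filtered rings. The Frobenius sends $\tau$ to $\tau^p$, so the same holds for their $C_p$-Tate constructions. Choose $e\ge1$ such that $\tau^e=0$ in all four rings.

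For an $\bF_p$-module with $S^1$-action, the $S^1$-Tate construction is naturally a retract of the $C_p$-Tate construction~\cite[Lemma~IV.4.12]{NS18}. Therefore, for every spectrum $N$ with trivial action,
\begin{equation}\label{eq:nil}
\tau^e=0\quad\text{on}\quad\pi_*(X_\bullet\otimes N\otimes\bF_p)^{tS^1}.
\end{equation}

Second, let $V_1$ be a connective finite $\bE_1$-ring of type $2$~\cite{Bur22}. The ring $V_1\otimes\THH(\bZ)$ is bounded in the cyclotomic $t$-structure, by the height zero case of~\cite{HW22}. By~\cite[\S2]{BHLS23} it therefore has a B\"okstedt class. That is, there are $d>0$ and $\mu\in\pi_d(V_1\otimes\THH(\bZ))^{hS^1}$ such that $\can(\mu)=0$ and $\varphi(\mu)$ is a unit in $\pi_*(V_1\otimes\THH(\bZ))^{tC_p}$.

Third, put $\kappa=2e(\lambda+d+1)$ and let $I$ be the fiber of $\bS\to\bF_p$.

\begin{lem}\label{lem:vanishing}
There are a nonzero finite $p$-torsion spectrum $V_2$ and a constant $c_0$ such that, for all $s\ge0$, the map $I^{\otimes s}\otimes V_2\to V_2$ factors through a $(\kappa s-c_0)$-connective spectrum.
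\end{lem}
\begin{proof}
For each $l$, Mitchell~\cite{Mit85} constructs a finite complex whose cohomology is free over the subalgebra $A(l)$ of the Steenrod algebra. Its Adams $E_2$-page has a vanishing line whose slope tends to zero as $l$ grows~\cite{AD73,MW81}. Choose $V_2$ with slope at most $1/\kappa$. Then the $s$-th term of a minimal Adams resolution of $V_2$ is $(\kappa s-c_0)$-connective. The canonical Adams resolution maps to the minimal one.
\end{proof}

Put $Y=V\otimes X$. By (b), the fiber of $\varphi\colon\gr^aY\to(\gr^{pa}Y)^{tC_p}$ is $(\lambda a+c')$-truncated for a constant $c'$. The additive constants in what follows depend on $V_2$, but $\lambda$, $d$ and $e$ do not.

\subsection{The Frobenius and the canonical map}
\begin{lem}\label{lem:phi}
The fiber of $\varphi\colon Y_1\to Y_1^{tC_p}$ is bounded above.
\end{lem}
\begin{proof}
Let $\Psi_a$ be the fiber of $Y_a\to Y_{pa}^{tC_p}$. By (b), the fiber in question is $\Psi_1$, and each $\Psi_a/\Psi_{a+1}$ with $a\ge1$ is bounded above. The map $\tau^e$ is zero on the homotopy of $Y$ and of $Y^{tC_p}$. So $\Psi_{1+2e}\to\Psi_1$ is zero on homotopy, and $\pi_*\Psi_1$ injects into $\pi_*(\Psi_1/\Psi_{1+2e})$.
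\end{proof}

For $1\le b\le a$ and $j\in\bZ$, define subgroups of $\pi_*Y_b^{tS^1}$ by
\[ \mathcal F_b^a=\mathrm{im}\bigl(\pi_*Y_a^{tS^1}\bigr)\qquad\text{and}\qquad \mathcal P_b^j=\mathrm{im}\bigl(\pi_*(\tau_{\ge j}Y_b)^{tS^1}\bigr). \]

\begin{lem}\label{lem:PF}
There is a constant $c_1$ such that $\mathcal P_b^j\subset\mathcal F_b^a$ whenever $j\ge(\lambda+d+1)a+c_1$.
\end{lem}
\begin{proof}
We have $\varphi(\mu x)=\varphi(\mu)\varphi(x)$, and $\varphi(\mu)$ is a unit. So there is a constant $c_1$ such that $\mu\colon\pi_i\gr^aY\to\pi_{i+d}\gr^aY$ is an isomorphism for $i\ge\lambda a+c_1$.

For such $i$, the equivariant self-map $\mu$ of $\tau_{\ge i+1}\gr^aY$ identifies its source with $\tau_{\ge i+d+1}\gr^aY$. On the $S^1$-Tate construction it acts as $\can(\mu)=0$. Hence
\[ \pi_*(\tau_{\ge i+d+1}\gr^aY)^{tS^1}\to\pi_*(\tau_{\ge i+1}\gr^aY)^{tS^1} \]
is zero. A class in $\pi_*(\tau_{\ge i+1}Y_a)^{tS^1}$ that comes from $\tau_{\ge i+d+1}Y_a$ therefore lifts to the fiber of $\tau_{\ge i+1}Y_a\to\tau_{\ge i+1}\gr^aY$. This fiber is $i$-connective, so its map to $Y_{a+1}$ factors through $\tau_{\ge i}Y_{a+1}$.

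We can thus raise the filtration by one at the cost of $d+1$ in connectivity. Repeating this $a-b$ times proves the lemma.
\end{proof}

\begin{lem}\label{lem:FP}
For each $b\ge1$ there is a constant $c_2$ such that $\mathcal F_b^{b+se}\subset\mathcal P_b^{\kappa s-c_2}$ for all $s\ge0$.
\end{lem}
\begin{proof}
By~\eqref{eq:nil}, applying $\tau^e$ to a class in $\pi_*(Y_{a+e}\otimes I^{\otimes i})^{tS^1}$ gives a class that lifts to $\pi_*(Y_a\otimes I^{\otimes(i+1)})^{tS^1}$. So every element of $\mathcal F_b^{b+se}$ lifts to $\pi_*(Y_b\otimes I^{\otimes s})^{tS^1}$. Now apply Lemma~\ref{lem:vanishing}, using that $V_0\otimes V_1\otimes X_b$ is bounded below.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
Fix $b\ge1$. By the choice of $\kappa$, for all large $s$ we have
\[ \kappa s-c_2\ge(\lambda+d+1)(b+(s+1)e)+c_1. \]
Lemmas~\ref{lem:PF} and~\ref{lem:FP} then give $\mathcal F_b^{b+se}\subset\mathcal F_b^{b+(s+1)e}$. So the tower $\{\pi_*Y_a^{tS^1}\}_a$ satisfies the Mittag-Leffler condition, uniformly in the degree.

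By (a), the towers $Y_a^{hS^1}$ and $(Y_a)_{hS^1}$ have limit zero, and hence so does $Y_a^{tS^1}$. A Mittag-Leffler tower with limit zero has zero stable images. Thus $\mathcal F_1^a=0$ for some $a$, and $\mathcal P_1^j=0$ for large $j$ by Lemma~\ref{lem:PF}.

Every class in $\pi_jY_1^{hS^1}$ lifts to $\pi_j(\tau_{\ge j}Y_1)^{hS^1}$. So $\can\colon\pi_jY_1^{hS^1}\to\pi_jY_1^{tS^1}$ is zero for large $j$. By Lemma~\ref{lem:phi} and~\cite[Lemma~II.4.2]{NS18}, the map $\varphi$ between the same groups is an isomorphism for large $j$. Hence the fiber $V\otimes\TC(X_1)$ of $\varphi-\can$ is bounded above.
\end{proof}

\begin{cor}\label{cor:TC}
For $X=\THH^{\mathrm{fil}}(\cM)$, there is a nonzero finite $2$-torsion spectrum $V$ such that $V\otimes\TC(X_1)$ is bounded above.
\end{cor}
\begin{proof}
Condition (a) is Lemma~\ref{lem:strata}. Condition (b) is Theorem~\ref{thm:Segal}, as $\widehat C$ is a $\bZ$-algebra. For (c), take $O=\THH(\EE^G)$. Its colimit is an $E^{hG}$-module, so it is annihilated by any finite complex of type $n+1$.
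\end{proof}

\section{Algebraic K-theory}\label{sec:K}
We return to $p=2$ and $X=\THH^{\mathrm{fil}}(\cM)$. We first prove Theorem~\ref{C}, and then deduce Theorem~\ref{A}.

\subsection{The relative term}
\begin{prop}\label{prop:relative}
After $2$-completion, the fiber of $\K(\cM)\to\K(\cM_0)$ is $\TC(X_1)$.
\end{prop}
\begin{proof}
For a filtered category $\cN$, let $\cN_0$ be its base change to graded spectra. Let $\cN^+$ be $\cN$ with the enrichment $\map^+_a=\map_{\max(a,0)}$. The filtered spectrum $\THH(\cN^+)$ has $0$-th term $\THH(\cN)$ and $0$-th layer $\THH(\cN_0)$. The cyclotomic trace therefore gives natural maps
\[ \mathrm{fib}\bigl(\K(\cN)\to\K(\cN_0)\bigr)\to\TC(\THH(\cN^+)_1)\to\TC(\THH^{\mathrm{fil}}(\cN)_1). \]
The outer terms take localization sequences to cofiber sequences. So it suffices to show that both maps are $2$-adic equivalences for $\cN=\cM^H$. Let $B$ be as in Lemma~\ref{lem:strata}(2).

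The ring $B_0$ is connective, and $B_0\to\gr^0B$ is surjective on $\pi_0$. The kernel on $\pi_0$ is nilpotent, since $\pi_0B_h=0$. So the first map is an equivalence by the Dundas--Goodwillie--McCarthy theorem~\cite{DGM13}.

For the second map, we show that $\THH(B^+)_1\to\THH(B)_1$ is an equivalence. The spectrum $\Sigma B^+_j$ is $\lceil j/h\rceil$-connective for every $j$. The skeletal filtration then shows that $\THH(B^+)_a$ is $(\lceil a/h\rceil-1)$-connective. Both filtrations are thus complete, and we may pass to associated gradeds in weights $a\ge1$.

Put $D=\gr^0B$. Shifting the weight is an autoequivalence of $\cN_0=\Perf(D)$, given by an invertible bimodule $L$. We have $\gr B=\bigoplus_{a\in\bZ}L^{\otimes a}$, and $\gr B^+$ is the tensor algebra $T=\bigoplus_{a\ge0}L^{\otimes a}$. Since $\gr B\otimes_T\gr B=\gr B$, we have $\THH(\gr B)=\THH(T;\gr B)$. For any graded $T$-bimodule $N$ there is a cofiber sequence
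\[ \THH(D;L\otimes_DN^{a-1})\to\THH(D;N^a)\to\THH(T;N)^a. \]
The bimodules $T$ and $\gr B$ agree in weights $\ge0$, which proves the claim.
\end{proof}

\subsection{D\'evissage}
Give $\fM$ and $\fM_0$ the $t$-structures in which $Y$ is connective if $Y_j\ge j$ for all $j$. The connective cover is given by $(\tau_{\ge0}Y)_j=P_jY_j$. We write $\pi_0^\heartsuit$ for the homotopy object in the heart.

The ring $\pi_0^G\EE_0=(\pi_0E)^G$ is finite over $Z$, and it acts on all homotopy groups. Say that $Y$ has \emph{finite type} if each $Y_j$ is bounded below and each $\pi_i^HY_j$ is finitely generated over $Z$. Say that $Y$ is \emph{coherent} if, in addition, each $Y_j$ is bounded above. By Theorem~\ref{thm:slices} and Remark~\ref{rem:fg}, objects of $\cM$ have finite type, and objects of $\cM_0$ and $\cT$ are coherent.

\begin{lem}\label{lem:approx}
Let $Y$ be an object of finite type in $\fM$ or $\fM_0$. Then there are maps from compact objects to $\tau_{\ge0}Y$ with arbitrarily highly connective cofibers. Consequently, the $t$-structure restricts to a bounded $t$-structure on coherent objects.
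\end{lem}
\begin{proof}
We construct objects $Y^{(l)}$ of finite type under $Y$, starting from $Y^{(0)}=Y$. They will have two properties: the fiber of $Y\to Y^{(l)}$ is compact and connective, and $(\tau_{\ge0}Y^{(l)})_j\ge j+l$ for all $j$.

For $0\le j<w$ and each cell $S$ of dimension $j+l$, choose finitely many generators of
\[ [S,Y^{(l)}_j]=[S,(\tau_{\ge0}Y^{(l)})_j]. \]
Each defines a map to $Y^{(l)}$ from the free module on $S$ in weight $j$. Let $Y^{(l+1)}$ be the cofiber of the sum of these maps. It has the required properties by Lemma~\ref{lem:cells}(3) and~\eqref{eq:period}.

The fiber of $Y\to Y^{(l)}$ maps to $\tau_{\ge0}Y$ with cofiber $\tau_{\ge0}Y^{(l)}$, which is $\lfloor l/w\rfloor$-connective. In particular, $\tau_{\ge0}Y$ has finite type. Finally, by~\eqref{eq:period}, an object is bounded in the $t$-structure exactly when its terms with $0\le j<w$ are bounded $G$-spectra.
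\end{proof}

\begin{prop}\label{prop:regular}
The coherent objects of $\fM_0$ are exactly those of $\cM_0$. The coherent objects of $\fM$ are exactly those of $\cT$.
\end{prop}
\begin{proof}
Let $N$ and $N'$ be coherent objects in the heart of $\fM_0$. By Lemma~\ref{lem:diagonal}, the spectrum $\map_{\CC}(N,N')$ has a finite filtration with layers
\[ \prod_j\map_{\HW}(Y\otimes N_j,N'_{j+l}), \]
for a fixed finite list of pairs $(Y,l)$. By~\eqref{eq:period}, the factors depend only on $j$ modulo $w$. For $0\le j<w$, the homotopy of $N_j$ and $N'_{j+l}$ lies in a fixed range of degrees. Since $\Xi$ has finite global dimension, $\map_\CC(N,N')$ is $(-b)$-connective for an integer $b$ independent of $N$ and $N'$.

Let $N/f$ be the Koszul complex on $f_1,\dots,f_s$. It is unchanged by $-\otimes_{Z_0}Z$, so
\[ \Sigma^{-s}\map_{\fM_0}(N,N')/f\simeq\map_{\fM_0}(N/f,N')\simeq\map_\CC(N/f,N'). \]
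Hence $\map_{\fM_0}(N,N')/f$ is $(-b)$-connective. The homotopy groups of $\map_{\fM_0}(N,N')$ are finitely generated by Lemma~\ref{lem:approx}. By Nakayama's lemma, $\map_{\fM_0}(N,N')$ is itself $(-b)$-connective.

Choose a map from a compact object to $N$ with $(b+1)$-connective cofiber $Q$. As $Q$ is coherent, the bound just proved gives $[N,Q]=0$. So $N$ is a retract of a compact object. This proves the first statement.

Now let $N$ be a coherent object in the heart of $\fM$. The map $N\to\pi_0^\heartsuit(N/\tau)$ is an epimorphism, and its kernel is a quotient of $\pi_0^\heartsuit(N(-1))$. Its target is a coherent $\gr\,\EE$-module, so it lies in $\cT$ by the first statement. Repeat this with the kernel. After $w$ steps we reach a quotient of $\pi_0^\heartsuit(N(-w))$, which is zero by Lemma~\ref{lem:cells}(1). Hence $N\in\cT$.
\end{proof}

\begin{lem}\label{lem:Gtheory}
Let $\Lambda$ be a finite $Z$-algebra, not necessarily commutative, and let $V$ be a finite $2$-local spectrum of type at least $2$. Then $V\otimes\K(\mathrm{mod}\,\Lambda)$ is bounded above, where $\mathrm{mod}\,\Lambda$ is the abelian category of finitely generated modules.
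\end{lem}
\begin{proof}
Filter by the dimension of support in $\mathrm{Spec}\,Z$. By localization and d\'evissage~\cite{Qui73}, the finitely many layers are sums of spectra $\K(D)$. Here $D$ is a division algebra of bounded dimension over a residue field of $Z$. The spectrum $\K(D)$ is a summand of the K-theory of a Severi--Brauer variety of bounded dimension~\cite[\S8]{Qui73}. Filtering that by support as well, we need a uniform upper bound for $V\otimes\K(L)$, where $L$ is finitely generated of bounded transcendence degree over a residue field of $Z$.

If $L$ has characteristic $2$, then $[L:L^2]$ is uniformly bounded, and the bound follows from Geisser--Levine~\cite{GL00}.

Suppose $L$ has characteristic $0$. By Gabber--Orgogozo~\cite{GO08}, the fraction field of a complete noetherian local domain of characteristic $0$ with residue field $k$ has $2$-cohomological dimension equal to the dimension of the domain. So $\mathrm{cd}_2L$ is uniformly bounded. By the classical Lichtenbaum--Quillen theorem~\cite{Voe03,CM21}, the fiber of $\K(L)/2\to L_{K(1)}\K(L)/2$ is bounded above in terms of $\mathrm{cd}_2L$. Finally, $V\otimes L_{K(1)}\K(L)=0$.
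\end{proof}

\begin{prop}\label{prop:devissage}
If $V$ has type at least $2$, then $V\otimes\K(\cT)$ and $V\otimes\K(\cM_0)$ are bounded above.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:regular} and the theorem of the heart~\cite{Bar15}, we may replace $\cT$ by its heart $\cA$. Let $\cA_H\subset\cA$ consist of the objects that restrict to zero on every proper subgroup of $H$. Restriction is $t$-exact, so the $\cA_H$ form a finite chain of Serre subcategories.

Consider the objects of $\fM$ that restrict to zero on every proper subgroup of $H$, and the functor $\Phi^H$ from these to filtered modules over $\FF=(\Phi^H\EE)[G/H]$. It has a fully faithful left adjoint, which regards a Borel $G/H$-spectrum as a free one. Give $\FF$-modules the $t$-structure in which $N$ is connective if each $N_j$ is $\lceil j/h\rceil$-connective. Both functors preserve connective objects, so $\Phi^H$ is $t$-exact. Both preserve finite type, by Remark~\ref{rem:fg}.

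The heart of $\FF$-modules is the category of modules over $\Lambda=\pi_0B_0$, with $B$ as in Lemma~\ref{lem:strata}. This is a finite $Z$-algebra. We obtain an exact functor $\cA_H\to\mathrm{mod}\,\Lambda$ with a fully faithful left adjoint. It is therefore a Serre quotient, and its kernel is the next term of the chain. Quillen's localization theorem and Lemma~\ref{lem:Gtheory} now give the claim for $\cT$. The same argument applies to $\cM_0$, with $\Lambda=\pi_0\gr^0B$.
\end{proof}

\subsection{Lichtenbaum--Quillen}\label{sec:LQ}
From now on $G\subset\Aut(\Gamma)$ is any finite cyclic subgroup. The complex supplied by Corollary~\ref{cor:TC} may have very large type. The next lemma lets us lower it.

\begin{lem}\label{lem:type}
Let $N$ be a $2$-local spectrum with $T(i)\otimes N=0$ for all $i\ge l$, where $T(0)=\mathbb Q$. Suppose $V\otimes N$ is bounded above for one nonzero finite $2$-local spectrum $V$. Then this holds for all finite $V$ of type at least $l$.
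\end{lem}
\begin{proof}
By the thick subcategory theorem~\cite{HS98}, it holds for all $V$ of type at least $i+1$, for some $i$. Suppose $i\ge l$, and let $V'$ have type $i$ with $v_i$-self-map $v$. Then $v$ acts invertibly on $\pi_*(V'\otimes N)$ in large degrees. Inverting $v$ gives zero, so $V'\otimes N$ is bounded above. Conclude by downward induction on $i$.
\end{proof}

\begin{thm}\label{thm:main}
For every finite $2$-local spectrum $V$ of type at least $n+2$, the spectrum $V\otimes\K(E^{hG})$ is bounded above.
\end{thm}
\begin{proof}
First let $G$ be a $2$-group, using Remark~\ref{rem:trivial} if it is trivial. Take $V$ as in Corollary~\ref{cor:TC}; we may assume that it has type at least $2$. By Propositions~\ref{prop:relative} and~\ref{prop:devissage}, both $V\otimes\K(\cM)$ and $V\otimes\K(\cT)$ are bounded above. By~\eqref{eq:loc}, so is $V\otimes\K(E^{hG})$. Since $E^{hG}$ is $L_n^f$-local, its K-theory is $T(i)$-acyclic for $i\ge n+2$~\cite[Theorem~C]{CMNN24}. Lemma~\ref{lem:type} finishes this case.

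In general, write $G=G'\times G''$, where $G'$ is a $2$-group and $G''$ has odd order. The $G'$-action on $E$ is nilpotent, so some $2^i$-th power of the invariant class $\prod_{g\in G'}gu$ lifts to $\pi_*E^{hG'}$~\cite{MNN19}. This gives a unit $y\in\pi_{2^j}E^{hG'}$ with $j\ge1$.

The group $G''$ acts on $\pi_2E/\fm$ through a faithful character, and hence also on $\pi_{2^j}E/\fm$. Projecting $y$ to the corresponding eigenspace, we may assume that it is an eigenvector. Its image modulo $\fm$ is unchanged, so it is still a unit. Then $E^{hG'}$ is a free $E^{hG}$-module on the even classes $y^i$, $0\le i<|G''|$. Base change followed by transfer is multiplication by the odd number $|G''|$ on $\K(E^{hG})$. So $\K(E^{hG})_{(2)}$ is a retract of $\K(E^{hG'})_{(2)}$.
\end{proof}

\begin{cor}\label{cor:LQ}
The fiber of $\K(E^{hG})_{(2)}\to L_{n+1}^f\K(E^{hG})$ is bounded above.
\end{cor}
\begin{proof}
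The fiber $N$ is $T(i)$-acyclic for $i\le n+1$ by construction, and for $i\ge n+2$ by~\cite[Theorem~C]{CMNN24}. If $V$ has type $n+2$, then $V\otimes N\simeq V\otimes\K(E^{hG})$ is bounded above. Apply Lemma~\ref{lem:type} with $l=0$.
\end{proof}

\subsection{Descent}
\begin{cor}\label{cor:descent}
Let $G\subset\Aut(\Gamma)$ be a cyclic $2$-group, and let $F$ be a finite $2$-local spectrum of type $n+1$. Then
\[ F\otimes\K(E^{hG})\longrightarrow F\otimes\K(E)^{hG} \]
has bounded above fiber.
\end{cor}
\begin{proof}
By Theorem~\ref{thm:main}, the map $F\otimes\K(A)\to F\otimes L_{T(n+1)}\K(A)$ has bounded above fiber for $A=E^{hG}$ and for $A=E$. Homotopy fixed points preserve bounded above spectra. It therefore suffices to know that
\[ L_{T(n+1)}\K(E^{hG})\to\bigl(L_{T(n+1)}\K(E)\bigr)^{hG} \]
is an equivalence. Since $\Perf(E^{hG})=\Perf(E)^{hG}$, this is the descent theorem for $2$-groups acting on $L_n^f$-local categories~\cite[Theorem~C]{CMNN24}.
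\end{proof}

\begin{thebibliography}{AMMN22}

\bibitem[ABG18]{ABG18} B.~Antieau, T.~Barthel and D.~Gepner, \emph{On localization sequences in the algebraic K-theory of ring spectra}, J. Eur. Math. Soc. 20 (2018).

\bibitem[AD73]{AD73} D.~W. Anderson and D.~M. Davis, \emph{A vanishing theorem in homological algebra}, Comment. Math. Helv. 48 (1973).

\bibitem[AK26]{AK26} G.~Angelini-Knoll, \emph{Syntomic cohomology of truncated Brown--Peterson spectra}, arXiv:2602.14380.

\bibitem[AKAR]{AKAR} G.~Angelini-Knoll, C.~Ausoni and J.~Rognes, \emph{Algebraic K-theory of real topological K-theory}, arXiv:2309.11463.

\bibitem[AKHW24]{AKHW24} G.~Angelini-Knoll, J.~Hahn and D.~Wilson, \emph{Syntomic cohomology of Morava K-theory}, arXiv:2410.07048.

\bibitem[AMMN22]{AMMN22} B.~Antieau, A.~Mathew, M.~Morrow and T.~Nikolaus, \emph{On the Beilinson fiber square}, Duke Math. J. 171 (2022).

\bibitem[AR02]{AR02} C.~Ausoni and J.~Rognes, \emph{Algebraic K-theory of topological K-theory}, Acta Math. 188 (2002).

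\bibitem[AR08]{AR08} C.~Ausoni and J.~Rognes, \emph{The chromatic red-shift in algebraic K-theory}, Enseign. Math. 54 (2008).

\bibitem[Bar15]{Bar15} C.~Barwick, \emph{On exact $\infty$-categories and the theorem of the heart}, Compos. Math. 151 (2015).

\bibitem[BHLS23]{BHLS23} R.~Burklund, J.~Hahn, I.~Levy and T.~M. Schlank, \emph{K-theoretic counterexamples to Ravenel's telescope conjecture}, arXiv:2310.17459.

\bibitem[BHSZ21]{BHSZ21} A.~Beaudry, M.~A. Hill, X.~D. Shi and M.~Zeng, \emph{Models of Lubin--Tate spectra via Real bordism theory}, Adv. Math. 392 (2021).

\bibitem[BL14]{BL14} C.~Barwick and T.~Lawson, \emph{Regularity of structured ring spectra and localization in K-theory}, arXiv:1402.6038.

\bibitem[BM08]{BM08} A.~J. Blumberg and M.~A. Mandell, \emph{The localization sequence for the algebraic K-theory of topological K-theory}, Acta Math. 200 (2008).

\bibitem[Bur22]{Bur22} R.~Burklund, \emph{Multiplicative structures on Moore spectra}, arXiv:2203.14787.

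\bibitem[CM21]{CM21} D.~Clausen and A.~Mathew, \emph{Hyperdescent and \'etale K-theory}, Invent. Math. 225 (2021).

\bibitem[CMNN20]{CMNN20} D.~Clausen, A.~Mathew, N.~Naumann and J.~Noel, \emph{Descent in algebraic K-theory and a conjecture of Ausoni--Rognes}, with an appendix by L.~Meier, N.~Naumann and J.~Noel, J. Eur. Math. Soc. 22 (2020).

\bibitem[CMNN24]{CMNN24} D.~Clausen, A.~Mathew, N.~Naumann and J.~Noel, \emph{Descent and vanishing in chromatic algebraic K-theory via group actions}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

\bibitem[DGM13]{DGM13} B.~I. Dundas, T.~G. Goodwillie and R.~McCarthy, \emph{The local structure of algebraic K-theory}, Springer, 2013.

\bibitem[GL00]{GL00} T.~Geisser and M.~Levine, \emph{The K-theory of fields in characteristic $p$}, Invent. Math. 139 (2000).

\bibitem[GO08]{GO08} O.~Gabber and F.~Orgogozo, \emph{Sur la $p$-dimension des corps}, Invent. Math. 174 (2008).

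\bibitem[Hew95]{Hew95} T.~Hewett, \emph{Finite subgroups of division algebras over local fields}, J. Algebra 173 (1995).

\bibitem[HHR16]{HHR16} M.~A. Hill, M.~J. Hopkins and D.~C. Ravenel, \emph{On the nonexistence of elements of Kervaire invariant one}, Ann. of Math. 184 (2016).

\bibitem[HS98]{HS98} M.~J. Hopkins and J.~H. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. 148 (1998).

\bibitem[HS20]{HS20} J.~Hahn and X.~D. Shi, \emph{Real orientations of Lubin--Tate spectra}, Invent. Math. 221 (2020).

\bibitem[HSS17]{HSS17} M.~Hoyois, S.~Scherotzke and N.~Sibilla, \emph{Higher traces, noncommutative motives, and the categorified Chern character}, Adv. Math. 309 (2017).

\bibitem[HW22]{HW22} J.~Hahn and D.~Wilson, \emph{Redshift and multiplication for truncated Brown--Peterson spectra}, Ann. of Math. 196 (2022).

\bibitem[HY18]{HY18} M.~A. Hill and C.~Yarnall, \emph{A new formulation of the equivariant slice filtration with applications to $C_p$-slices}, Proc. Amer. Math. Soc. 146 (2018).

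\bibitem[KMN23]{KMN23} A.~Krause, J.~McCandless and T.~Nikolaus, \emph{Polygonic spectra and TR with coefficients}, arXiv:2302.07686.

\bibitem[Lev22]{Lev22} I.~Levy, \emph{The algebraic K-theory of the $K(1)$-local sphere}, arXiv:2209.05314.

\bibitem[Mit85]{Mit85} S.~A. Mitchell, \emph{Finite complexes with $A(n)$-free cohomology}, Topology 24 (1985).

\bibitem[MNN19]{MNN19} A.~Mathew, N.~Naumann and J.~Noel, \emph{Derived induction and restriction theory}, Geom. Topol. 23 (2019).

\bibitem[MW81]{MW81} H.~Miller and C.~Wilkerson, \emph{Vanishing lines for modules over the Steenrod algebra}, J. Pure Appl. Algebra 22 (1981).

\bibitem[NS18]{NS18} T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).

\bibitem[Qui73]{Qui73} D.~Quillen, \emph{Higher algebraic K-theory I}, Lecture Notes in Math. 341, Springer, 1973.

\bibitem[TW13]{TW13} B.~Torrecillas and T.~Weigel, \emph{Lattices and cohomological Mackey functors for finite cyclic $p$-groups}, Adv. Math. 244 (2013).

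\bibitem[Ull13]{Ull13} J.~Ullman, \emph{On the slice spectral sequence}, Algebr. Geom. Topol. 13 (2013).

\bibitem[Voe03]{Voe03} V.~Voevodsky, \emph{Motivic cohomology with $\bZ/2$-coefficients}, Publ. Math. IH\'ES 98 (2003).

\bibitem[Wal84]{Wal84} F.~Waldhausen, \emph{Algebraic K-theory of spaces, localization, and the chromatic filtration of stable homotopy}, Lecture Notes in Math. 1051, Springer, 1984.

\end{thebibliography}
\end{document}
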